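\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\s{\mathbb{S}}
\def\r{\mathbb{R}}
\def\C{\mathbb{C}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\arctanh}{arctanh}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stability and isoperimetry in the Berger spheres]{Stable constant mean curvature surfaces and the isoperimetric problem in the Berger spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in every Berger sphere $\s^3_\alpha$, $\alpha>0$. The solutions are rotational spheres, except when $\alpha\le\alpha_*\approx0.166$, in which case Hopf tori replace them on one interval of volumes. We also classify the compact orientable stable constant mean curvature surfaces of $\s^3_\alpha$ for $0<\alpha\le4$: they are spheres or coverings of Hopf tori. For $\alpha>4$, those with $H^2\ge3/2$ are spheres.
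\end{abstract}

\maketitle

\section{Introduction}
Consider a compact, connected, orientable surface $\Sigma$ immersed with constant mean curvature $H$ (a CMC surface) in an oriented Riemannian $3$-manifold. If $N$ is its unit normal and $A$ its shape operator, the second variation of the area is governed by
\[
Q(f)=-\int_\Sigma fLf,\qquad L=\Delta+q,\qquad q=|A|^2+\mathrm{Ric}(N).
\]
The surface is \emph{stable} when $Q(f)\ge0$ for all $f$ with $\int_\Sigma f=0$. In that case $Q$ has index at most one. The boundaries of isoperimetric regions are stable.

In the round $3$-sphere only the geodesic spheres are stable \cite{BCE}, and stable tori in space forms are flat \cite{RR}. Torralbo and Urbano \cite{TU,TU2} studied the Berger spheres $\s^3_\alpha$, where $\alpha=1$ is the round metric. They determined which CMC spheres and Hopf tori are stable, and showed that a stable surface has genus at most one if $\alpha_1\le\alpha\le4/3$, with $\alpha_1\approx0.217$. For $1/3\le\alpha<1$ they classified the stable surfaces and solved the isoperimetric problem. For $\alpha>1$ they conjectured that the spheres are the only isoperimetric surfaces, and even the only stable ones. Later Viana \cite{V} proved that the isoperimetric surfaces are spheres or tori when $\alpha$ is sufficiently small. Numerical comparisons with other candidates are in \cite{KT}. Very recently Espinar and Mira \cite{EM} settled both questions in the Riemannian Heisenberg group; see also Chen, Kao and Lien \cite{CKL} for the sub-Riemannian one.

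Our first result (Theorem \ref{thm:stable}) classifies the stable surfaces for $0<\alpha\le4$, that is, in all the Berger spheres of non-negative scalar curvature. It also covers every $\alpha>4$ when $H^2\ge3/2$. Our second result (Theorem \ref{thm:iso}) solves the isoperimetric problem for all $\alpha>0$. This proves the isoperimetric part of the conjecture of \cite{TU}. Its stability part remains open when $\alpha>4$ and $H^2<3/2$.

The main step for $\alpha<1$ is Theorem \ref{thm:tori}, which says that CMC tori of index one cover Hopf tori. Its proof counts Jacobi fields of a harmonic map into $\s^3$, the analogue of a map considered in \cite{LR} for $\s^2\times\r$. It uses Jacobi functions like those of Pinkall and Sterling \cite{PS}, infinitesimal Moutard transformations, and a comparison of the energy index with the spectral index in the spirit of Karpukhin \cite{K}. For $\alpha>1$ we follow \cite{CKL,EM} in applying to surfaces of any genus the function that \cite{TU} used on spheres. The Heisenberg dilations are replaced by a $\C^2$-valued test function, and by a comparison of isoperimetric profiles as in \cite{BP}.

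\section{Berger spheres}
Let $g_1$ be the round metric of the unit sphere $\s^3\subset\C^2$, and put $\tau=\sqrt\alpha$. The Berger sphere $\s^3_\alpha$ is $\s^3$ with the metric given at the point $z$ by
\[
\langle X,Y\rangle=g_1(X,Y)+(\alpha-1)g_1(X,iz)g_1(Y,iz).
\]
Its volume is $2v$, where $v=\pi^2\tau$, and $\xi=iz/\tau$ is a unit Killing field. Write $X^h=X-\langle X,\xi\rangle\xi$. The Levi-Civita connection is
\begin{equation}\label{eq:conn}
\nabla^\alpha_XY=\nabla^1_XY+(\tau-\tau^{-1})\bigl(\langle X,\xi\rangle\, iY^h+\langle Y,\xi\rangle\, iX^h\bigr),
\end{equation}
so $\nabla^\alpha_X\xi=\tau iX^h$. Let $\Pi$ be the Hopf map onto the \emph{unit} sphere of $\r^3$. It doubles horizontal lengths, and we orient $\r^3$ so that $d\Pi(iX^h)=\Pi\times d\Pi(X)$. For $a\in\r^3$, the conditions $\langle K_a,\xi\rangle=\tau\langle\Pi,a\rangle$ and $d\Pi(K_a)=2\,\Pi\times a$ define a Killing field $K_a$.

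The Hopf torus $\mathcal T_\alpha(H)$ is the preimage under $\Pi$ of a circle, chosen so that the mean curvature is $H\ge0$. The torus $\mathcal T_\alpha(0)$ is the Clifford torus. We collect the known facts that we need.

\begin{theorem}[\cite{AR,T,TU}]\label{thm:known}~
\begin{enumerate}
\item Up to congruences, the CMC spheres of $\s^3_\alpha$ form a smooth family of rotational surfaces $\mathcal S_\alpha(H)$, and $\mathcal S_\alpha(0)$ is a great sphere. Their Abresch--Rosenberg differential vanishes. If $Lf=1$ on $\mathcal S_\alpha(H)$, this sphere is stable if and only if $\int f\ge0$. The integral is positive for all $H$ when $\alpha>\alpha_0\approx0.121$.
\item $\mathcal T_\alpha(H)$ is stable if and only if $\alpha\le1/3$ and $H\le\frac{1-3\alpha}{2\sqrt{\alpha(1-2\alpha)}}$.
\item If $\alpha<1$ and $\Sigma$ is stable of genus $g\ge2$, then $\alpha<1/4$ and
\[
\int_\Sigma\bigl(H^2+1+(1-\alpha)\langle N,\xi\rangle^2\bigr)\le2\pi.
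\]
\end{enumerate}
\end{theorem}
Part (3) is contained in Theorem 6 and formula (6.1) of \cite{TU}.

\section{Surfaces in the Berger spheres}
Let $\Phi:\Sigma\to\s^3_\alpha$ be a CMC immersion of a compact, connected, orientable surface of genus $g$. It is real analytic. We use the constants
\[
h=H^2,\quad b=1-\alpha,\quad c=h+1,\quad \mu=H+i\tau,\quad m=|\mu|^2=c-b,
\]
and the functions
\[
C=\langle N,\xi\rangle,\qquad x=C^2,\qquad s=1-x,\qquad W=c-bx=m+bs>0.
\]
The mean value of $f$ over $\Sigma$ is denoted by $[f]$. For a vector-valued $f$, $Q(f)$ is the sum of $Q$ over its real components.

Let $\nu=N^h\in\C^2$, and consider the $1$-forms $\gamma=\langle\cdot,\xi\rangle$ and $\delta=\langle\cdot,-i\nu\rangle$ on $\Sigma$. They are orthogonal and have length $|\nu|=\sqrt s$. We orient $\Sigma$ so that $*\gamma=\delta$. From \eqref{eq:conn},
\begin{equation}\label{eq:div}
dC=\tau\delta-\gamma\circ A,\qquad \dv\gamma=2HC,\qquad \dv\delta=-2\tau C.
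\end{equation}
Thus $\int C=0$, and $\beta=H\gamma-\tau\delta$ is closed. Since $A-H$ anticommutes with the rotation by a right angle, we also have $\delta\circ A=*dC+2H\delta+\tau\gamma$.

The open set $\{s>0\}$ has full measure, and all frame computations are made there. By \eqref{eq:conn},
\begin{equation}\label{eq:frame1}
\begin{aligned}
d\Phi&=\frac i\tau\gamma\,\Phi-\frac1s(C\gamma+i\delta)\,\nu,\\
d\nu&=(C\gamma-i\delta)\,\Phi+\Bigl(-\frac Cs\,dC+i\omega+\frac i\tau\gamma\Bigr)\nu,
\end{aligned}
\end{equation}
where $s\omega=*dC+2H\delta+2\tau x\gamma$.

When differentiating real or $\r^n$-valued functions, we represent the $1$-form $(a_1\gamma+a_2\delta)/\sqrt s$ by the complex number $a_1+ia_2$, so that $*$ is multiplication by $i$. Define $\zeta$ by $dC=\sqrt s\,\zeta$, and put
\[
\Lambda=|\zeta|^2+2\re(\mu\zeta),\qquad \rho=|1+\mu\zeta/W|.
\]
By \eqref{eq:div}, $\frac12|A-H|^2=|\zeta+\bar\mu|^2=\Lambda+m$. The Gauss equation and the formula $\mathrm{Ric}(N)=2\alpha+4bs$ (see \cite{TU}) then give
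\begin{equation}\label{eq:q}
K=4bx-\Lambda,\qquad q=4W+2\Lambda=2W(1+\rho^2)+\frac{2b}{W}|\nabla C|^2,
\end{equation}
and $q\ge2m+4bs$. The Abresch--Rosenberg differential vanishes exactly when $\rho\equiv0$; this is formula (4.1) of \cite{TU}.

Let $p=\Pi\circ\Phi$, $e_1=d\Pi(N)/(2\sqrt s)$ and $e_2=p\times e_1$. Equations \eqref{eq:frame1} project to
\begin{equation}\label{eq:frame2}
dp=-2C\,e_1-2i\,e_2,\qquad \langle de_1,e_2\rangle=\omega=(i\zeta+2iH+2\tau x)/\sqrt s .
\end{equation}
Taking the divergence,
\begin{equation}\label{eq:lap}
-\tfrac14\Delta p=(1+x)\,p-\sqrt s\,(He_1+\tau Ce_2).
\end{equation}
The map $J=\tau Cp-\sqrt s\,e_2$ satisfies $\langle J,a\rangle=\langle K_a,N\rangle$. Hence $LJ=0$, as well as $LC=0$.

The second formula below is the analogue of \cite[Lemma 3.2]{EM}.

\begin{lemma}
For smooth functions $\chi,\varphi$ on $[-1,1]$,
\begin{align}
\int\chi'(C)\,s\zeta&=-2\bar\mu\int C\chi(C),\label{eq:Ia}\\
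\int\chi'(C)\,\Lambda&=4b\int C\chi(C)+2\pi(g-1)\bigl(\chi(1)-\chi(-1)\bigr),\label{eq:Ib}\\
\int\varphi(C)(\rho^2-1)&=2\pi m(g-1)\int_{-1}^1\frac{\varphi(t)\,dt}{(c-bt^2)^2}.\label{eq:Ic}
\end{align}
\end{lemma}
\begin{proof}
As $s\zeta=\langle dC,\gamma\rangle+i\langle dC,\delta\rangle$, \eqref{eq:Ia} follows from \eqref{eq:div}. For $\chi=1$, \eqref{eq:Ib} follows from $\int C=0$, and for $\chi(t)=t$ it is the Gauss--Bonnet formula. It remains to treat $\chi=(1-t^2)\psi$. By $LC=0$, \eqref{eq:q} and \eqref{eq:Ia},
\[
0=\int\dv(\psi\nabla C)=\int\bigl(\psi's(\Lambda-2\re\mu\zeta)-C\psi(4W+2\Lambda)\bigr)=\int(\chi'\Lambda-4bC\chi).
\]
Finally $W^2(\rho^2-1)=m\Lambda+2bs\re(\mu\zeta)$, so \eqref{eq:Ic} follows from the first two formulas with $\chi'(t)=m\varphi(t)/(c-bt^2)^2$.
\end{proof}

\section{Stability of constant mean curvature tori}

\begin{theorem}\label{thm:tori}
Let $\alpha<1$. A CMC torus of $\s^3_\alpha$ on which $Q$ has index at most one is a finite covering of a Hopf torus.
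\end{theorem}

\begin{proof}
If $C\equiv0$, then $\xi$ is tangent to $\Sigma$ and the conclusion holds. We assume $C\not\equiv0$ and derive a contradiction.

\smallskip
\emph{Step 1: a harmonic map and its frame.}
Since $|J|^2=1-bx$, the map $\Psi=(J,\sqrt b\,C)$ takes values in the unit sphere of $\r^4$. As $L\Psi=0$, it is harmonic and $q=|d\Psi|^2$. Let $Y=Hp+\sqrt s\,e_1$. From \eqref{eq:frame2},
\begin{equation}\label{eq:dJ}
\begin{aligned}
dJ&=\sqrt s(\tau\zeta-2i)\,p+i(\zeta+2H)\,e_1+C(\zeta-2i\tau)\,e_2,\\
dY&=2C\sqrt s\,p-C(\zeta+2H)\,e_1+(i\zeta+2\tau x)\,e_2=*(C\,dJ-J\,dC).
\end{aligned}
\end{equation}
The squares of the four complex numbers representing $d\Psi$ add up to $-4(\mu\zeta+W)$. So $\Psi$ is conformal only if $\rho\equiv0$, which \eqref{eq:Ic} excludes for $g=1$. The holomorphic Hopf differential of $\Psi$ is therefore nonzero, and there is a flat coordinate $z=t_1+it_2$ with $\langle\Psi_z,\Psi_z\rangle=1$. Here $\langle\,,\rangle$ is extended bilinearly to $\C^4$, and $*dz=-i\,dz$.

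The form $Q$ is conformally invariant. Unless $dA$ is written, we now use the metric $|dz|^2$, for which $L=\Delta+P$ with $P=4|\Psi_z|^2\ge4$. Write $\partial=\partial_z$, and define
\[
S=\tfrac12\Bigl(CJ+iY,\ \sqrt b\,x-\frac{1+i\tau H}{\sqrt b}\Bigr):\Sigma\to\C^4 .
\]
By \eqref{eq:dJ}, $\partial S=C\Psi_z$ and $\bar\partial S=(\bar\partial C)\Psi$. Since $\langle Y,J\rangle=\tau HC$, we have $\langle S,\Psi\rangle=0$. It follows that $\langle S,\Psi_z\rangle=0$ and that $\langle S,S\rangle$ is constant. At a zero of $C$ this constant equals $(\tau+iH)^2/4b\ne0$.

Choose $k\in\C\setminus\{0\}$ so that $S_2=kS$ satisfies $\langle S_2,S_2\rangle=1$, and let $S_1$ be the vector product of $\Psi,\Psi_z,S_2$. The frame $\Psi,\Psi_z,S_1,S_2$ is orthonormal. Differentiating its scalar products and using $\bar\partial\Psi_z=-P\Psi/4$, we find that $\partial S_1=j_1\Psi_z$ for some complex function $j_1$, and that $\bar\partial S_1$ is a multiple of $\Psi$. Put $j_2=kC$. Equating mixed derivatives gives
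\begin{equation}\label{eq:S}
\partial S_l=j_l\Psi_z,\qquad \bar\partial S_l=(\bar\partial j_l)\Psi,\qquad Lj_l=0\qquad(l=1,2).
\end{equation}
Consequently $\Psi_{\bar z}=\frac P4\Psi_z-\sum(\bar\partial j_l)S_l$ and $\Psi_{zz}=-\Psi-\sum j_lS_l$. Multiplying both identities by $\Psi_{\bar z}$,
\begin{equation}\label{eq:P}
(\bar\partial j_1)^2+(\bar\partial j_2)^2=1-P^2/16,\qquad \partial P=2\,\bar\partial(j_1^2+j_2^2).
\end{equation}

\smallskip
\emph{Step 2: a dimension bound.}
Let $\mathcal N\subset\ker L$ be the real span of $C$, $\re j_1$ and $\im j_1$. Define $\{f,f'\}$ by $df\wedge df'=\{f,f'\}\,dt_1\wedge dt_2$. Let $\mathcal F$ be the real span of $P_{t_1}$, $P_{t_2}$ and the functions $\{j,j'\}$ with $j,j'\in\mathcal N$. We claim that
\begin{equation}\label{eq:dim}
\dim\mathcal F\le2 .
\end{equation}

By \eqref{eq:S}, $i(j_l\Psi-2S_l)$ is a primitive of $*(j_l\,d\Psi-\Psi\,dj_l)$. Taking real and imaginary parts, we get for each $j\in\mathcal N$ a map $R_j:\Sigma\to\r^4$ with
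\[
dR_j=*(j\,d\Psi-\Psi\,dj),\qquad \langle R_j,\Psi\rangle\in\mathcal N .
\]
Moreover, $*(j\,dj'-j'dj)$ is exact for all $j,j'\in\mathcal N$. For $j'=C$ this follows from the last component of $R_j$. The remaining pair is covered by the identity
\[
*(j_1d\bar j_1-\bar j_1dj_1)=i\,d\bigl(|j_1|^2+2\langle S_1,\bar S_1\rangle\bigr),
\]
which is again a consequence of \eqref{eq:S}.

Next we show that
\begin{equation}\label{eq:orth}
\int\phi\,jj'=0\qquad\text{for }\phi\in\mathcal F\text{ and }j,j'\in\mathcal N .
\end{equation}
By polarization we may take $j'=j$. For a constant direction $w$ we have $\int P_wj^2=-\int jL(j_w)=0$. For $f,f'\in\mathcal N$, exactness and Stokes' theorem give
\[
0=\int(f\,dj-j\,df)\wedge(f'dj-j\,df')=2\int j^2\,df\wedge df'.
\]
This proves \eqref{eq:orth}.

Since $\Delta R_j=-2\{j,\Psi\}$, we have
\[
L(j'R_j)=-2j'\{j,\Psi\}-2j\{j',\Psi\}+2\{j',j\}\Psi .
\]
Hence $L(jR_{j'}-j'R_j)=4\{j,j'\}\Psi$. Also $L\Psi_w=-P_w\Psi$. So there is a linear map $\phi\mapsto U_\phi$ on $\mathcal F$ such that $LU_\phi=\phi\Psi$ and $\langle U_\phi,\Psi\rangle$ is a sum of products of two elements of $\mathcal N$. By \eqref{eq:orth}, $Q(U_\phi)=0$.

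For $e\in\r^4$ let $e^\top=e-\langle e,\Psi\rangle\Psi$. Then
\[
Le^\top=P(e+\langle e,\Psi\rangle\Psi)-2\sum_l\langle e,\Psi_{t_l}\rangle\Psi_{t_l},
\]
and $\langle LU_\phi,e^\top\rangle=0$. Therefore
\[
Q(U_\phi+e^\top)=Q(e^\top)=\int P\bigl(3\langle e,\Psi\rangle^2-|e|^2\bigr).
\]
The quadratic form $\int P\langle e,\Psi\rangle^2$ is non-negative and has trace $\int P$. So $Q(e^\top)\le0$ on the plane $E$ spanned by its two lowest eigenvectors.

If $\dim\mathcal F\ge3$, there is a nonzero pair $(\phi,e)\in\mathcal F\times E$ for which the four components of $U_\phi+e^\top$ are orthogonal to the first eigenfunction of $L$. The index assumption forces $L(U_\phi+e^\top)=0$. The part of this equation orthogonal to $\Psi$ reads
\[
Pe^\top=2\sum_l\langle e,\Psi_{t_l}\rangle\Psi_{t_l}.
\]
The vectors $\Psi_{t_1},\Psi_{t_2}$ are orthogonal and $2|\Psi_{t_l}|^2=P\pm4$. Multiplying by them gives $\langle e,\Psi_{t_l}\rangle=0$, so $e^\top\equiv0$. Thus $e=0$, and then $\phi=0$. This contradiction proves \eqref{eq:dim}.

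\smallskip
\emph{Step 3: the dimension of $\mathcal N$ cannot be $3$, $2$ or $1$.}
If $j,j'\in\mathcal N$ are independent, a primitive $X$ of $*(j\,dj'-j'dj)$ is not constant, by analyticity. Hence $\{j,j'\}=-\frac12\Delta X\not\equiv0$.

\emph{Suppose $\dim\mathcal N=3$.} Every bivector of $\mathcal N$ is decomposable, so the brackets span a $3$-dimensional space. This contradicts \eqref{eq:dim}.

\emph{Suppose $\dim\mathcal N=2$.} Take a basis $C,j$, and let $dX=*(C\,dj-j\,dC)$. Then $\bar\partial X$ is a nonzero constant multiple of $C\bar\partial j_1-j_1\bar\partial C$. Put
\[
I_1=\int C^3\bar\partial j_1,\qquad I_2=\int j_1^3\bar\partial C.
\]
We first show that $I_1=0$. The last component $\sigma$ of $S_1$ is a constant multiple of $\langle Y\times J,J_z\rangle$. By \eqref{eq:dJ}, $\langle Y\times J,dJ\rangle=i\sqrt s(\mu\zeta+2W)$. So $\sigma$ is a constant multiple of $(m\,dC+2W\beta)(\partial_z)$. By \eqref{eq:S}, $\sqrt b\,I_1=\int C^2\bar\partial\sigma=-2\int C\sigma\bar\partial C$. This is a linear combination of
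\[
\int CW\,dC\wedge\beta\qquad\text{and}\qquad\int C\langle dC,m\,dC+2W\beta\rangle\,dA=\int CsW^2(\rho^2-1)\,dA .
\]
The first integral vanishes because $\beta$ is closed, and the second by \eqref{eq:Ic}. So $I_1=0$.

Now \eqref{eq:orth} and \eqref{eq:P} give $0=\int Cj_1\partial P=-\frac43(I_2+k^2I_1)$, whence $I_2=0$. By \eqref{eq:P} again, $\int X\partial P$ is a multiple of
\[
\int(j_1^2+k^2C^2)(C\bar\partial j_1-j_1\bar\partial C)=\tfrac43(k^2I_1-I_2)=0 .
\]
As $\int X\Delta X\ne0$, the element $\Delta X$ of $\mathcal F$ is not a combination of $P_{t_1}$ and $P_{t_2}$. By \eqref{eq:dim}, $P_w\equiv0$ for some direction $w\ne0$.

A function $f$ on the torus with $\bar\partial f_w=0$ has $f_w=0$. So by \eqref{eq:P} both $j_1^2+j_2^2$ and
\[
(j_1\bar\partial j_2-j_2\bar\partial j_1)^2=(j_1^2+j_2^2)(1-P^2/16)-(\partial P)^2/16
\]
are constant in the direction $w$. The same is then true of $\bar\partial X$, and so of $X$. Take Cartesian coordinates $(r_1,r_2)$ on the universal cover with $X=X(r_2)$. Then $Cj_{r_2}=jC_{r_2}$. By analyticity, $j=a(r_1)C$ for some function $a$ on a strip around any line $r_1=\mathrm{const}$ on which $C\not\equiv0$. Along this line $X'(r_2)=\pm a'(r_1)C^2$ does not change sign. Being monotone in $r_2$ and doubly periodic, $X$ is constant, a contradiction.

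\emph{Suppose $\dim\mathcal N=1$.} Then $j_1=k_1C$ for a constant $k_1$. Let $\kappa=k_1^2+k^2$. By \eqref{eq:P}, $\kappa(\bar\partial C)^2=1-P^2/16\le0$, so $\kappa\bar\partial C=-|\kappa|\partial C$. The second equation in \eqref{eq:P} now says that $P+2|\kappa|C^2$ is constant, and thus
\[
L(C_w)=4|\kappa|C^2C_w .
\]
If $\kappa\ne0$, choose $w$ with $C_w\not\equiv0$. Then $Q$ is negative on both the positive and the negative part of $C_w$, so the index is at least two. If $\kappa=0$, then $P=4$ and $\Psi_z$ is real. Hence $\Psi_{zz}=\Psi_{z\bar z}=-\Psi$, which gives $j_2\equiv0$. Both cases are contradictory.
\end{proof}

\section{Stability of compact surfaces}

\begin{theorem}\label{thm:stable}
Let $\Phi:\Sigma\to\s^3_\alpha$ be a stable immersion, with constant mean curvature $H\ge0$, of a compact, connected, orientable surface. Assume that $\alpha\le4$ or that $H^2\ge3/2$. Then either $\Sigma$ is the sphere $\mathcal S_\alpha(H)$, or
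\[
\alpha\le\frac13,\qquad H\le\frac{1-3\alpha}{2\sqrt{\alpha(1-2\alpha)}},
\]
and $\Phi$ is a finite covering of $\mathcal T_\alpha(H)$.
\end{theorem}

The case $\alpha=1$ is in \cite{BCE}. A surface with a stable finite covering is itself stable. So the other cases follow from Theorems \ref{thm:known} and \ref{thm:tori}, together with Propositions \ref{prop:small} and \ref{prop:large} below.

\begin{remark}
Conversely, Theorem \ref{thm:known} says which spheres and embedded Hopf tori are stable. On a covering of a Hopf torus $L=\Delta+4c$, so it is stable exactly when its flat metric has $\lambda_1\ge4c$.
\end{remark}

\begin{proposition}\label{prop:small}
If $\alpha<1$, there are no stable surfaces of genus $g\ge2$.
\end{proposition}
\begin{proof}
Suppose that $\Sigma$ is one. By Theorem \ref{thm:known}, $\alpha<1/4$ and $\int(c+bx)\le2\pi$. We use two test functions to get incompatible conditions on $\theta=[x]$.

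The first one, modelled on \cite{BCE}, is $f=-\frac14\Delta p$. By \eqref{eq:frame2} and \eqref{eq:lap},
\[
\begin{aligned}
df={}&2C\sqrt s(\zeta-\mu)\,p+C(\mu\zeta-2-2bx+2i\tau H)\,e_1\\
&-i\bigl((H+i\tau(2x-1))\zeta+2(c+x)-2i\tau Hx\bigr)e_2,
\end{aligned}
\]
and $|f|^2=(1+x)^2+s(h+\alpha x)$. Substituting $|\zeta|^2=\Lambda-2\re(\mu\zeta)$ and $q=4W+2\Lambda$, we get $|df|^2-q|f|^2=a_2\Lambda+2s\re(a_1\zeta)+a_0$, where
\[
\begin{aligned}
a_2&=-(c+b)+(3h-5\alpha)x-6bx^2,\\
a_1&=H(c+b-6bx)-i\tau(2+3h+\alpha+2bx),\\
a_0&=4c(c+b)x+4b(4+\alpha-3h)x^2+8b^2x^3 .
\end{aligned}
\]
By \eqref{eq:Ib} and \eqref{eq:Ia},
\[
\begin{aligned}
\int a_2\Lambda&=4b\int\bigl(-(c+b)x+(h-\tfrac53\alpha)x^2-\tfrac65bx^3\bigr)-\tfrac{32\pi}{15}(5+b)(g-1),\\
\int2s\re(a_1\zeta)&=4\int\Bigl(\alpha\bigl((2+3h+\alpha)x+\tfrac23bx^2\bigr)-h\bigl((c+b)x-2bx^2\bigr)\Bigr).
\end{aligned}
\]
Adding the three terms,
\[
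Q(f)=16\int\bigl(\alpha cx+bx^2+\tfrac15b^2x^3\bigr)-\tfrac{32\pi}{15}(5+b)(g-1).
\]
Since $\int f=0$, stability and the area bound give
\[
(1+\alpha h+b^2/5)\,\theta\ge\tfrac1{15}(5+b)(c+b\theta).
\]
For $b\in[3/4,1]$ we have $b^2/5-b(5+b)/15\le-7/40$ and $(5+b)/15\ge23/60$. Hence $(99+30h)\theta\ge46(1+h)$, and so
\begin{equation}\label{eq:theta}
h\le\frac{53}{16},\qquad 1-\theta\le\frac{53-16h}{99}.
\end{equation}

The second test function is a linearized form of Hersch's balancing argument. For $Z\in\r^3$ write $Z=Z_0p+Z^\top$ and $Z^\top=Z_1e_1+Z_2e_2$. As $p$ is not constant, the linear map $Z\mapsto\int Z^\top$ is positive definite. Choose $Z$ with $\int(p-Z^\top)=0$. Put
\[
w=\sqrt s\,(HZ_1+\tau CZ_2),\qquad D=\tfrac14|\nabla Z_0|^2=|Z^\top|^2-sZ_1^2 .
\]
We have $|p-Z^\top|^2=1+|Z^\top|^2$ and $\int q=4\int(c+bx)+8\pi(g-1)\ge8\int(c+bx)$. Using also $q\ge2m+4bs$, we obtain
\[
0\le\tfrac14Q(p-Z^\top)\le\int\Bigl((1+x)(1+Z_0)^2+D-2(c+bx)-(\tfrac m2+bs)|Z^\top|^2\Bigr).
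\]
By \eqref{eq:lap} and the choice of $Z$, the three functions
\[
w-(1+x)Z_0,\qquad D+Z_0w-(1+x)Z_0^2,\qquad Z_0-|Z^\top|^2
\]
have integral zero. Adding them with coefficients $4$, $2$, $4$ gives
\[
[\mathcal P]\ge1+2h+(2b-1)\theta\ge1+2h+\theta/2,
\]
where
\[
\mathcal P=2sZ_0-(1+x)Z_0^2+2(2+Z_0)w-(1+\tfrac m2+bs)|Z^\top|^2-3sZ_1^2 .
\]

Let $\eta=\frac h5+\frac1{15}$, which is less than $1$ by \eqref{eq:theta}. Maximizing over $Z_1$ and $Z_2$, the sum of the last three terms of $\mathcal P$ is at most $(2+Z_0)^2$ times
\[
\frac{hs}{1+\frac m2+(3+b)s}+\alpha xs\le\frac{2h}{10+h-\alpha}+\frac1{16}\le\eta .
\]
Maximizing next over $Z_0$ gives $\mathcal P\le(3+x)^2/(1+x-\eta)-8$. This bound is convex in $x$, and $1-\theta\le\frac35(1-\eta)$ by \eqref{eq:theta}. Thus
\[
[\mathcal P]+8\le\frac{16\,\theta}{2-\eta}+\frac{9(1-\theta)}{1-\eta}
=\frac1{2-\eta}\Bigl(16+(2+7\eta)\frac{1-\theta}{1-\eta}\Bigr)\le\frac{86+21\eta}{5(2-\eta)} .
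\]
Using \eqref{eq:theta} once more,
\[
9+2h+\frac{23+8h}{99}\le\frac{86+21\eta}{5(2-\eta)} .
\]
The left side is affine in $h$ and the right side is convex. At $h=0$ the left side exceeds $9.2$ and the right side is below $9.1$. At $h=53/16$ the left side is $16.125$ and the right side is below $16$. So the inequality fails on all of $[0,53/16]$, a contradiction.
\end{proof}

For $\alpha>1$ we set
\[
y=\sqrt{|b|/c},\qquad \vartheta=\arctan(yC),\qquad F=1+\vartheta\tan\vartheta .
\]
The estimate in the next lemma is similar to those of \cite{CKL,EM}.

\begin{lemma}\label{lem:F}
If $\alpha>1$ and $g\ge1$, then $Q(F)=-4c\kappa\int F$ for a number $\kappa$ with
\[
\kappa\ge1,\qquad [F]\le\kappa(1+[s]).
\]
In particular, $\mathrm{Area}(\Sigma)\,Q(F)\le-2c\left(\int F\right)^2$.
\end{lemma}
\begin{proof}
We have $W=c\sec^2\vartheta$ and $d\vartheta=yc\,dC/W$. So \eqref{eq:q} and $LC=0$ become
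\[
q=2\sec^2\vartheta\,\bigl(c(1+\rho^2)-|\nabla\vartheta|^2\bigr),\qquad \Delta\vartheta=-2c(1+\rho^2)\tan\vartheta .
\]
As a function of $\vartheta$, $F$ satisfies $F''=2F\sec^2\vartheta$ and $F\sec^2\vartheta-F'\tan\vartheta=1$. Hence $LF=2c(1+\rho^2)$, and $\kappa$ is given by $2(\kappa-1)[F]=[F(\rho^2-1)]$.

Put $n=[F]-1$, $\sigma=[s]$ and $d=[s(\rho^2-1)]$. Since $0\le s\le F$, formula \eqref{eq:Ic} gives $0\le d\le2(\kappa-1)[F]$. Thus $\kappa\ge1$, which settles the case $n\le\sigma$. By \eqref{eq:Ia} with $\chi(C)=\vartheta$, and because $|b|<m$,
\[
2n=\frac{|b|}m\Bigl[-\frac{s\mu\zeta}W\Bigr]\le[s(1+\rho)]\le\sigma+\sqrt{\sigma(\sigma+d)} .
\]
If $n>\sigma$, it follows that
\[
(\kappa-1)(1+n)\ge\frac d2\ge\frac{2n}\sigma(n-\sigma)\ge\frac{1+n}{1+\sigma}(n-\sigma).
\]
This is $1+n\le\kappa(1+\sigma)$. The last assertion follows from $[F]\le2\kappa$.
\end{proof}

\begin{proposition}\label{prop:large}
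Let $\alpha>1$. If $\alpha\le4$ or $H^2\ge3/2$, every CMC surface of genus $g\ge1$ has index at least two.
\end{proposition}
\begin{proof}
Let $\epsilon=1-1/\alpha\in(0,1)$ and $\lambda=\tau(1+\epsilon)$, and consider
\[
u=\nu+i\lambda C\Phi:\Sigma\to\C^2 .
\]
By \eqref{eq:frame1},
\[
du=\bigl(-\epsilon C\gamma+i(\lambda\,dC-\delta)\bigr)\Phi+\frac1s\Bigl(C(\lambda\delta-dC)+i\bigl(*dC+2H\delta+\tfrac1\tau\gamma\bigr)\Bigr)\nu .
\]
We take the divergence, using \eqref{eq:div}, \eqref{eq:frame1}, $\Delta C=-qC$ and $q=4W+2\Lambda$. The result is
\[
Lu=\Bigl(2H(1-\epsilon x)-2\epsilon\langle dC,\gamma\rangle+\frac{iC}\tau(2-\epsilon s)\Bigr)\Phi+(2+\epsilon+\epsilon x)\,\nu .
\]
Therefore $Q(u)=-\int a$, where
\[
a=2+\epsilon+\epsilon x-\epsilon^2xs=(1+\epsilon x)^2+(1+\epsilon)(1-\epsilon x).
\]

Let $r=\vartheta\cot\vartheta\in(0,1]$. Then $2F\,dC=d(C(F+r))$. Also $\dv(\gamma\Phi)=(2HC+is/\tau)\Phi-C\nu$. Integrating by parts, we obtain $\int F\,Lu=\int B$, where
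\[
B=\Bigl(2H(F+\epsilon xr)+\frac{iC}\tau(2F+\epsilon sr)\Bigr)\Phi+\bigl((2+\epsilon)F-\epsilon xr\bigr)\nu .
\]
With $\ell=4(1-\epsilon)x+(2+\epsilon)^2s$,
\[
|B|^2=4h(F+\epsilon xr)^2+F^2\ell-\epsilon^2xsr\bigl(6F-(1-\epsilon s)r\bigr)\le FG,
\]
where $G=4h\bigl(F-1+(1+\epsilon x)^2\bigr)+F\ell$.

Suppose that the index is at most one. Since $Q(F)<0$, every real function $f$ satisfies $Q(f)Q(F)\le(\int F\,Lf)^2$. Summing over the components of $u$ gives
\[
Q(u)Q(F)\le\Bigl|\int B\Bigr|^2\le\int F\int G,
\]
that is,
\begin{equation}\label{eq:key}
4c\kappa[a]\le[G].
\end{equation}

\emph{Assume $\alpha\le4$.} Then $\epsilon\le3/4$ and $|b|=\alpha\epsilon\le4\epsilon$. From $F-1\le|b|x/c$ and $a\ge(1+\epsilon x)^2$,
\[
4ca-G\ge\frac hc\bigl(4a-\ell-4|b|x\bigr)+\frac1c\bigl(4a-\ell-|b|x\ell\bigr).
\]
Here $4a-\ell=(4-\epsilon^2)s+(4+12\epsilon)x-4\epsilon^2xs$. So the first bracket is at least $(4-5\epsilon^2)s+4(1-\epsilon)x>0$. Using $s+x=1$ and $|b|(1-\epsilon)=\epsilon$, the second bracket equals
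\[
(4-\epsilon^2)s^2+\bigl(8+12\epsilon-5\epsilon^2-|b|(2+\epsilon)^2\bigr)xs+(4+8\epsilon)x^2 .
\]
The middle coefficient is at least $8-4\epsilon-21\epsilon^2-4\epsilon^3\ge8-22\epsilon\ge-12\epsilon$. So the second bracket is at least
\[
3(s-2\epsilon x)^2+4(1-\epsilon)(1+3\epsilon)x^2>0.
\]
Hence $G<4ca$ everywhere, contradicting \eqref{eq:key}.

\emph{Assume $h\ge3/2$}, and let $\sigma=[s]$. By Lemma \ref{lem:F} and $a\ge(1+\epsilon x)^2+(1+\epsilon)s$,
\[
[F]-1+[(1+\epsilon x)^2]\le\kappa\bigl(\sigma+[(1+\epsilon x)^2]\bigr)\le\kappa([a]-\epsilon\sigma).
\]
Also $[F\ell]\le\kappa(2+\epsilon)^2(1+\sigma)$ and $a\ge2+\epsilon$. So \eqref{eq:key} implies
\[
4(2+\epsilon)+6\epsilon\sigma\le(2+\epsilon)^2(1+\sigma).
\]
This inequality is affine in $\sigma$, and it fails at both $\sigma=0$ and $\sigma=1$. This is a contradiction.
\end{proof}

\section{The isoperimetric problem}
Let $I(V)$, $0<V<2v$, be the least area of a surface enclosing volume $V$ in $\s^3_\alpha$. We use the following standard facts \cite{BP,R}.
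\begin{itemize}
\item Solutions exist and are smooth, embedded, stable CMC surfaces. Solutions whose volumes converge in $(0,2v)$ subconverge smoothly to a solution.
\item $I$ is continuous, $I(V)=I(2v-V)$, and $I(V)\sim(36\pi V^2)^{1/3}$ as $V\to0$.
\item Orient a solution by its inner normal, and deform it with normal speed $f$, where $\int f\ne0$. The area $\mathcal A(V)\ge I(V)$ of the deformed surfaces has $\mathcal A'=2H$ and $\mathcal A''=Q(f)/(\int f)^2$ at the initial volume.
\item If the Ricci curvature is positive, as it is for $\alpha<1$, then $I$ is strictly concave and $I'_+\le2H\le I'_-$.
\end{itemize}
Solutions are connected. Indeed, on each component either the Jacobi function $C$ changes sign, or $C\equiv0$ and $q=4c$. So $Q$ takes negative values on each component, and stability allows only one.

The area of $\mathcal S_\alpha(H)$, as a function of $c=H^2+1$, is given by \eqref{eq:Ic} with $\rho=0$:
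\begin{equation}\label{eq:area}
\mathsf A(c)=
\begin{cases}
\dfrac{2\pi}{\sqrt{bc}}\,\Gamma\bigl(\sqrt{b/c}\bigr),&\alpha<1,\\[3mm]
\dfrac{2\pi}c\Bigl(1+\dfrac{1+y^2}y\arctan y\Bigr),&\alpha>1,
\end{cases}
\end{equation}
where $\Gamma(t)=t+(1-t^2)\arctanh t$. We let $H$ range over $\r$, reversing the orientation for $H<0$. The normal speed $f_0$ of this family satisfies $Lf_0=2$ and $\int f_0=-\mathsf A'(c)$. Hence the enclosed volume, which is defined modulo $2v$, is
\[
\mathsf V(H)=-\int_H^\infty\mathsf A'(1+t^2)\,dt .
\]
A great sphere bisects the volume, so $\mathsf V(0)/v$ is an odd integer. It depends continuously on $\alpha$ and equals $1$ for $\alpha=1$. Thus $\mathsf V(0)=v$ for all $\alpha$. When $\alpha>\alpha_0$ we have $\mathsf A'<0$ by Theorem \ref{thm:known}, and $\mathsf V:\r\to(0,2v)$ is a diffeomorphism.

The area elements of a fixed surface are related by
\begin{equation}\label{eq:mono}
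\alpha^{-1/2}dA_\alpha=\bigl(1-C_1^2+C_1^2/\alpha\bigr)^{1/2}dA_1,
\end{equation}
where $C_1$ is the function $C$ for the round metric. So the area of a great sphere divided by the area $2v$ of the Clifford torus is strictly decreasing in $\alpha$. It equals $1$ at a single value $\alpha_*\approx0.166$, already observed in \cite{TU}, which is the root of
\[
1+\frac{\alpha}{\sqrt{1-\alpha}}\arctanh\sqrt{1-\alpha}=\pi\sqrt\alpha .
\]

\begin{theorem}\label{thm:iso}
Up to congruences, the solutions of the isoperimetric problem in $\s^3_\alpha$ for volumes $0<V\le v=\pi^2\sqrt\alpha$ are as follows.
\begin{enumerate}
\item If $\alpha>\alpha_*$, they are exactly the spheres $\mathcal S_\alpha(H)$, $H\ge0$, one for each volume.
\item If $\alpha\le\alpha_*$, there is $V_\alpha\in(0,v]$ such that they are spheres $\mathcal S_\alpha(H)$ for $V<V_\alpha$ and Hopf tori $\mathcal T_\alpha(H)$ for $V>V_\alpha$. For $V=V_\alpha$ both types occur, and no other. Moreover $V_\alpha=v$ if and only if $\alpha=\alpha_*$.
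\end{enumerate}
\end{theorem}

\begin{proof}
The case $\alpha=1$ is classical.

\emph{Let $\alpha>1$.} Define $I_S$ on $(0,2v)$ by $I_S(\mathsf V(H))=\mathsf A(c)$. Then $I_S'=2H$ and $I_S''=2/\mathsf A'$. By \eqref{eq:area}, $(c\mathsf A)'<0$, and so $I_SI_S''>-2c$.

The quotient $I/I_S$ tends to $1$ at both ends of $(0,2v)$, and it is at most $1$ at $v$. So it attains a minimum $\lambda\le1$. Let $\mathsf V(H_0)$ be any point of minimum, and let $\Sigma$ be a solution with this volume and mean curvature $H$. Suppose that its genus is positive, and deform it with speed $F$. Then $\mathcal A$ touches $\lambda I_S$ from above. Hence $H=\lambda H_0$, and by Lemma \ref{lem:F}
\[
-2(1+H^2)\ge\mathcal A\mathcal A''\ge\lambda^2I_SI_S''>-2\lambda^2(1+H_0^2)\ge-2(1+H^2),
\]
which is absurd. So $\Sigma$ is a sphere and $\lambda=1$.

We have shown that $I\ge I_S$, and that all solutions are spheres where equality holds. The set $\{I=I_S\}$ is closed and nonempty. It is also open, because spheres close to an embedded one are embedded. Therefore it is all of $(0,2v)$.

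\emph{Let $\alpha<1$.} By Theorem \ref{thm:stable}, every solution is a sphere or a Hopf torus. The torus $\mathcal T_\alpha(H)$ has area $2v/\sqrt c$ and encloses the volume $v(1-H/\sqrt c)$. Hence
\[
D(V)=I(V)^2-4V(2v-V)\le0,
\]
with equality exactly when a Hopf torus is a solution. For small $V$ we have $D<0$.

Suppose that $D$ has a first zero $V_\alpha\in(0,v]$. The solutions for $V<V_\alpha$ are spheres. As $V\uparrow V_\alpha$ they converge to a solution $\mathcal S_\alpha(H_1)$ with $2H_1=I'_-(V_\alpha)$. Write $c_l=1+H_l^2$. From $D'_-(V_\alpha)\ge0$ we get $H_1\mathsf A(c_1)\ge2(v-V_\alpha)$, and so
\begin{equation}\label{eq:first}
c_1\mathsf A(c_1)^2\ge4v^2 .
\end{equation}

We claim that no sphere $\mathcal S_\alpha(H_2)$ is a solution for a volume $V_2\in(V_\alpha,v]$. Otherwise we may choose $V_2$ to minimize $D$ on $[V_\alpha,2v-V_\alpha]$, since the solutions are spheres wherever $D<0$. For every deformation of this sphere, $\mathcal A^2-4V(2v-V)$ has a local minimum at $V_2$. The first derivative gives $H_2\mathsf A(c_2)=2(v-V_2)$, and so
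\begin{equation}\label{eq:second}
c_2\mathsf A(c_2)^2=4v^2+D(V_2)\le4v^2 .
\end{equation}
The second derivative shows that $\widetilde Q(f)=\mathsf A\,Q(f)+4c_2(\int f)^2$ is a non-negative quadratic form. With $\mathsf A$ and $\mathsf A'$ evaluated at $c_2$,
\[
\widetilde Q(f_0)=2\mathsf A'(\mathsf A+2c_2\mathsf A'),\qquad \widetilde Q(f_0,1)=-2\mathsf A(\mathsf A+2c_2\mathsf A').
\]
Stability gives $\mathsf A'\le0$. So the Cauchy--Schwarz inequality for $\widetilde Q$ forces $\mathsf A+2c_2\mathsf A'\le0$, which by \eqref{eq:area} means $\Gamma'(\sqrt{b/c_2})\ge0$. The function $\Gamma'(t)=2-2t\arctanh t$ is strictly decreasing, and $H_1>H_2\ge0$ by the strict concavity of $I$. Hence $c_1\mathsf A(c_1)^2<c_2\mathsf A(c_2)^2$. This contradicts \eqref{eq:first} and \eqref{eq:second}, and proves the claim.

In particular, some Hopf torus is a solution if and only if the Clifford torus is one. For $\alpha>\alpha_*$ it is not, because a great sphere has smaller area. This proves (1).

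For $\alpha=\alpha_*>\alpha_0$, the only CMC sphere bisecting the volume is the great sphere, and it has the same area as the Clifford torus. So both are solutions, and $V_\alpha=v$. Finally, the fraction of the total volume enclosed by a surface does not depend on $\alpha$. By \eqref{eq:mono}, for $\alpha<\alpha_*$ the Clifford torus is still a solution, while no sphere of volume $v$ is. Thus $V_\alpha$ exists and $V_\alpha<v$.
\end{proof}

\end{document}
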